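# Almost-square pegs in every Jordan curve, and trapezoidal pegs in every rectifiable one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Jordan curve in the plane, with no regularity assumption, inscribes quadrilaterals whose shape is arbitrarily close to a square, or to any prescribed rectangle. We also prove that every rectifiable Jordan curve inscribes every isosceles trapezoid. This completes the classification of the quadrilaterals inscribed in all rectifiable curves. Finally, every Jordan curve of finite 2-variation inscribes every rectangle.

## 1. Introduction

A plane set *inscribes* a quadrilateral if it contains the vertices of a similar copy of it. Toeplitz asked in 1911 whether every Jordan curve inscribes a square. The difficulty is that squares on smooth approximations of the curve may shrink to a point.

Vrećica and Živaljević [VZ] proposed to keep track of shrinking configurations in the Fulton–MacPherson compactification, which remembers their limiting shape. They carried this out for smooth curves, and discussed in [VZ, §7.1] how it might extend to general ones. For a general curve it is not clear that even the compactified problem has a solution. The squares on the approximations might shrink as fast as the approximation error, and so leave no trace on the curve.

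### Previous results

* **Smooth curves.** Greene and Lobb proved that they inscribe every rectangle [GL1], and indeed every cyclic quadrilateral [GL2].
* **Rectangles in rough curves.** After work of Stromquist [St], Tao [Ta] and Greene–Lobb [GL3], Asano and Ike [AI1] proved that every *Liouville regular* curve inscribes every rectangle. This class contains the rectifiable curves, the curves of finite $p$-variation for $p<2$ [LP, AI2], and the boundaries of Hölder domains [AI2]. It does not contain all Jordan curves [AI2].
* **Trapezoids.** A quadrilateral inscribed in the circle and in all triangles is an isosceles trapezoid [Pa]. Every isosceles trapezoid is known to be inscribed in convex curves and in piecewise $C^1$ curves without cusps [Ma, GL2]. Barber [Ba] treated curves that are locally Lipschitz graphs, for a restricted range of trapezoids. He notes that the method of [AI1] needs a monotonicity property which fails for trapezoids.
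* **Arbitrary Jordan curves.** They inscribe many rectangles (Vaughan; Schwartz [Sc]). Greene and Lobb [GL4] showed that the angles between their diagonals fill a set of measure at least $4\,\mathrm{Area}/\mathrm{diam}^2$. These results do not produce a shape close to a square.

### New results

**Theorem A.** *Let $C$ be any Jordan curve, $R$ any rectangle, and $N>0$. For all sufficiently small $h>0$ there is a similar copy of $R$ of diameter at least $Nh$ whose vertices all lie within distance $h$ of $C$.*

Inequality (5) below is a quantitative form. Call four points an *$\varepsilon$-square* if they lie within $\varepsilon s$ of the respective vertices of a square of diameter $s>0$.

**Corollary 1.** *Every Jordan curve $C$ contains an $\varepsilon$-square for every $\varepsilon>0$. Consequently:*

1. *The closure of the configuration space of four distinct points of $C$, in the Fulton–MacPherson compactification $F[\mathbb R^2,4]$, contains a genuine or an infinitesimal square.*
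2. *If for some $\varepsilon>0$ the curve contains no $\varepsilon$-square of diameter less than $\varepsilon$, then it inscribes a square.*
3. *There are diffeomorphisms $\varphi$ of the plane, arbitrarily $C^1$-close to the identity, such that $\varphi(C)$ inscribes a square.*

Items 1 and 2 follow by compactness. For item 3, move the four points with bump functions supported in discs of radius $s/4$.

The second theorem gives exact inscriptions. The *2-variation* of a path $c$ on $[a,b]$ is
$$V(c;[a,b])=\sup\sum_i|c(t_{i+1})-c(t_i)|^2,$$
where the supremum is over partitions. It is finite for rectifiable paths and for $\frac12$-Hölder paths. A point $p=c(t_0)$ is a *tangent point* if $(c(t)-p)/|c(t)-p|\to\pm v$ as $t\to t_0^\pm$, for some unit vector $v$.

**Theorem B.** *Let $C$ be a Jordan curve of finite 2-variation. Then $C$ inscribes every rectangle. If $C$ has two tangent points, then it inscribes every isosceles trapezoid.*

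Almost every point of a rectifiable curve is a tangent point. Together with [Pa], this gives:

**Corollary 2.** *A quadrilateral is inscribed in every rectifiable Jordan curve if and only if it is an isosceles trapezoid (rectangles included).*

We do not settle Toeplitz's conjecture itself: the rectangles in Theorem A may still shrink as $h\to0$.

### Method

The Lagrangian formulation, the avoidance of the diagonal, and the use of action to prevent shrinking come from Greene–Lobb [GL2, GL3] and Asano–Ike [AI1]. The underlying area identity was used by Tao [Ta]. For rectangles, Proposition 3 below is a quantitative counterpart of the existence of a nontrivial critical value in [AI1].

We prove Proposition 3 by stretching holomorphic discs with moving boundary conditions, in the manner of Gromov [Gr] and Oh [Oh]. Neither Floer homology nor sheaves are needed. There are two further ideas.

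* For Theorem A we approximate by lattice polygons. On these, a rectangle that is only boundedly many mesh lengths across has small action, however much the curve spirals.
* For trapezoids we first show that a counterexample could be modified to contain a straight segment. On that segment the two unequal weights in the symplectic form can be exchanged at no cost in energy. This replaces monotonicity.

## 2. The action estimate

Identify the plane with $\mathbb C$ and put $\lambda=\frac12(x\,dy-y\,dx)$. An isosceles trapezoid $T$ is described by parameters $r\in(0,\frac12]$ and $\theta\in(0,\pi)$. Its similar copies are the solutions of
$$rz_1+(1-r)z_3=rz_2+(1-r)z_4,\qquad z_2-z_4=e^{i\theta}(z_1-z_3),\tag{1}$$
apart from those in which all four points coincide. Rectangles have $r=\frac12$.

**Proposition 3.** *There is $\kappa=\kappa(r,\theta)>0$ with the following property. Let $\gamma:\mathbb R/\mathbb Z\to\mathbb C$ be a positively oriented Jordan polygon enclosing area $A$, whose interior contains a disc of radius $\delta$. If $r<\frac12$, assume also that $\gamma$ meets some open disc of radius $\delta$ exactly in a diameter. Then there are $\tau_1,\dots,\tau_4\in\mathbb R$ such that the points $z_j=\gamma(\tau_j)$ satisfy (1),*
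$$0\le\tau_3-\tau_1\le1,\qquad 0\le\tau_4-\tau_2\le1,\tag{2}$$
*and*
$$\kappa\delta^2\ \le\ \mathcal A:=r\int_{\tau_1}^{\tau_2}\gamma^*\lambda+(1-r)\int_{\tau_3}^{\tau_4}\gamma^*\lambda\ \le\ rA-\kappa\delta^2.\tag{3}$$

The proof is in §5. By the first equation in (1), the *action* $\mathcal A$ does not depend on the choice of origin. We use the proposition through the following consequence.

**Lemma 4.** *In Proposition 3, let $s=\operatorname{diam}\{z_1,\dots,z_4\}$. Let $\beta$ be a subarc of $\gamma$ from $z_1$ to $z_2$, and $\beta'$ a subarc from $z_3$ to $z_4$, with $\beta\cup\beta'\ne\gamma$. Let $\beta_i$ run over the components of $\beta\setminus[z_1,z_2]$ and of $\beta'\setminus[z_3,z_4]$. Then*
$$\kappa\delta^2\le s^2+\sum_i(\operatorname{diam}\beta_i)^2.\tag{4}$$

*Proof.* Conditions (2) and (3) are invariant under reparametrization. So we may assume that $\beta$ and $\beta'$ each have parameter length less than $\frac12$. Then $\tau_2-\tau_1$ and $\tau_4-\tau_3$ differ by less than $\frac12$ from integers $n$ and $n'$, and
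$$\mathcal A=r\int_\beta\lambda+(1-r)\int_{\beta'}\lambda+\big(rn+(1-r)n'\big)A .$$
By (2), $|n-n'|\le1$. Hence $rn+(1-r)n'$ is congruent to $0$, $r$ or $1-r$ modulo $1$, and so it does not lie in $(0,r)$. By (3),
$$\Big|r\int_\beta\lambda+(1-r)\int_{\beta'}\lambda\Big|\ge\kappa\delta^2 .$$

Each $\beta_i$, closed up by the segment joining its ends, is a Jordan polygon of area at most $(\operatorname{diam}\beta_i)^2$. Replacing $\beta$ and $\beta'$ by their chords therefore changes the left side by at most the sum in (4). With the origin at $z_1$, the chords contribute at most $s^2$. ∎

## 3. Proof of Theorem A

Let $\Omega$ be the interior of $C$, and fix a disc $B(q,2\delta)\subset\Omega$. Since $C$ is a Jordan curve, there is a nondecreasing function $\mu$, with $\mu(t)\ge t$ and $\mu(t)\to0$ as $t\to0$, such that any two points of $C$ at distance at most $t$ are joined by a subarc of $C$ of diameter at most $\mu(t)$.

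Take the square grid of mesh $h<\delta/4$. There are Jordan polygons made of grid edges that lie in $\Omega$ and surround $B(q,\delta)$. Let $\gamma$ be one of maximal area, and let $U\subset\Omega$ be its interior. Each edge of $\gamma$ has an *outer square*, namely the adjacent closed grid square on the side away from $U$.

Every outer square $Q$ meets $C$. Otherwise $Q\subset\Omega$. The plane graph $\gamma\cup\partial Q$ is 2-connected, so its unbounded face is bounded by a cycle, and that cycle would contradict maximality. In particular, $\gamma$ lies within $\sqrt2\,h$ of $C$.

**Lemma 5.** *Any two points $x,y\in\gamma$ are joined by a subarc of $\gamma$ of diameter at most $3\mu(|x-y|+3h)$.*

*Proof.* We may assume $x\ne y$. Join $x$ to $C$ by a segment in an outer square, stopping at the first point of $C$. Do the same for $y$. Connect the two endpoints by a short arc of $C$. This gives a path $P\subset\overline\Omega\setminus U$ from $x$ to $y$ with
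$$\operatorname{diam}P\le\mu(|x-y|+3h)+3h .$$
Of the two subarcs of $\gamma$ from $x$ to $y$, let $\beta$ be the one for which the loop $\beta-P$ has even winding number on $U$.

We claim that $\beta$ lies within $\sqrt2\,h$ of $P$. If not, choose a point of $\beta$ that is farther from $P$ and interior to a grid edge. The outer square $Q$ of that edge misses $P$. Crossing the edge shows that the winding number of $\beta-P$ is odd on the interior of $Q$.

On the other hand, $Q$ contains a point of $C$, and this point is not on the loop. The winding number near it is zero, because it is a limit of points outside $\overline\Omega$ and the loop lies in $\overline\Omega$. This contradiction proves the claim. Thus
$$\operatorname{diam}\beta\le\mu(|x-y|+3h)+6h\le3\mu(|x-y|+3h).\qquad∎$$

Apply Proposition 3 to $\gamma$, with $r=\frac12$ and the angle $\theta$ of $R$. Let $s$ be the diameter of the resulting configuration, and choose $\beta,\beta'$ by Lemma 5.

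A segment of length at most $s$ meets $O(1+s/h)$ grid edges. A simple grid path leaves the segment at most once along each edge. So the sum in (4) has $O(1+s/h)$ terms, each at most $9\mu(s+3h)^2$. Since $s\le\mu(s+3h)$, we obtain
$$\Big(1+\frac sh\Big)\,\mu(s+3h)^2\ \ge\ \kappa'\delta^2,\tag{5}$$
where $\kappa'>0$ depends only on $R$. If $\beta\cup\beta'=\gamma$, so that Lemma 4 does not apply, then $2\delta\le6\mu(s+3h)$ and (5) holds anyway.

If $s\le2Nh$, the left side of (5) is at most $(1+2N)\,\mu((2N+3)h)^2$, which tends to $0$ with $h$. Hence $s>2Nh$ for all small $h$. The vertices lie within $2h$ of $C$. Replacing $h$ by $h/2$ proves Theorem A. ∎

## 4. Proof of Theorem B

**Lemma 6.** *Suppose a Jordan curve $C$ of finite 2-variation has two tangent points and does not inscribe $T$. Then some Jordan curve of finite 2-variation contains a straight segment and does not inscribe $T$.*

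*Proof.* The tangent points $p_1,p_2$ divide $C$ into closed arcs $C_-$ and $C_+$. Let $v_j$ be the unit tangent at $p_j$ pointing into $C_+$. For small $h>0$, let $g_h$ be the orientation-preserving similarity with $g_h(p_j)=p_j+hv_j$ for $j=1,2$. Then $g_h\to\mathrm{id}$ as $h\to0$. Put
$$C_h=C_-\cup g_h(C_+)\cup[p_1,p_1+hv_1]\cup[p_2,p_2+hv_2].$$

Choose $\eta>0$ so small that a copy of $T$ of diameter $s$ never fits in a strip of width $2\eta s$. Near $p_j$, use coordinates in which $p_j=0$ and $v_j=1$. In a fixed small disc about $p_j$, for all small $h$, we have
$$C_-\subset\{x\le0,\ |y|\le\eta|x|\},\qquad g_h(C_+)\subset\{x\ge h,\ |y|\le\eta(x-h)\}.$$
The part of $C_-$ outside these two discs has positive distance from $C_+$. So $C_h$ is a Jordan curve for small $h$. It clearly has finite 2-variation.

Suppose that $C_h$ contains the vertex set $T_h$ of a copy of $T$, of diameter $s_h$, for a sequence $h\to0$. Since $C$ does not inscribe $T$, a subsequence of the $T_h$ shrinks to a point. No $T_h$ is contained in $C_-$ or in $g_h(C_+)$, so that point is some $p_j$.

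In the coordinates above, $T_h$ then has a vertex with $x\ge0$ and a vertex with $x\le h$. Hence all its vertices satisfy $-s_h\le x\le h+s_h$, and therefore $|y|\le\eta s_h$. This contradicts the choice of $\eta$. ∎

By Lemma 6, it suffices to prove that $C$ inscribes $T$ when either $r=\frac12$ or $C$ contains a segment.

Let $c:\mathbb R/\mathbb Z\to\mathbb C$ parametrize $C$ positively. By Boedihardjo–Geng [BG, Theorem 2.2], there are partitions with mesh tending to $0$ whose piecewise linear interpolations $\gamma_n$ are Jordan polygons. They converge uniformly to $c$. For large $n$ they satisfy the hypotheses of Proposition 3 with one fixed $\delta$.

Let $s_n$ be the diameter of the resulting configuration on $\gamma_n$. If $s_n\not\to0$, a subsequence converges to a copy of $T$ inscribed in $C$, and we are done.

Suppose instead that $s_n\to0$. Since $c$ is an embedding, we can choose $\beta$ and $\beta'$ in Lemma 4 with parameter intervals $I_n$ and $I_n'$ whose lengths tend to $0$. Then (4) gives
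$$\kappa\delta^2\le s_n^2+V(\gamma_n;I_n)+V(\gamma_n;I'_n).$$
Enlarge both intervals to the nearest partition points. By convexity, the 2-variation of a polygonal path is attained on a set of its vertices. Hence $V(\gamma_n;I_n)\le V(c;I_n)$, and likewise for $I_n'$.

For a continuous path of finite 2-variation, $V(c;I)\to0$ uniformly as $|I|\to0$ [FV, Proposition 5.8]. So the right side tends to $0$, a contradiction. ∎

## 5. Proof of Proposition 3

Under (2) we have $\mathcal A=A(\tau_2-\tau_1)+O(1)$, uniformly for curves of bounded length in a bounded region. So quadruples with bounded action are bounded, modulo simultaneous integer translation, and we may pass to limits. By rounding corners and halving $\delta$, it therefore suffices to treat **smooth** $\gamma$.

After a similarity we may assume that:

* $\delta=1$, and the interior of $\gamma$ contains $B(q,1)$;
* $0\in\gamma$;
* if $r<\frac12$, then $\gamma\cap B(0,1)=(-1,1)$.

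### 5.1 A boundary value problem

For $S\ge1$, attach two fixed caps to the ends of the rectangle $[-1,S+1]\times[0,1]$ to form a smooth compact convex domain $\Sigma\subset\mathbb C$. Parametrize $\partial\Sigma$ counterclockwise by arclength $t\in\mathbb R/\ell\mathbb Z$, with $t=x$ on the bottom side. We regard functions on $\partial\Sigma$ as $\ell$-periodic functions of $t$. Put
$$I_L=[-1,0],\qquad I_R=[S,S+1],\qquad t_0=S+\tfrac12,\qquad J=[t_0-\tfrac38,\,t_0+\tfrac38],$$
and $Q_\bullet=I_\bullet\times[0,1]$ for $\bullet\in\{L,R\}$.

Choose two smooth functions on $\mathbb R$, with transition profiles independent of $S$.

* The function $\alpha_1$ is nondecreasing, with $\alpha_1(t+\ell)=\alpha_1(t)+\pi$. It vanishes on $[-1,S+1]$, increases by $\pi-\theta$ along the right cap, is constant along the top side, and increases by $\theta$ along the left cap.
* The function $k>0$ satisfies $k(t+\ell)=1/k(t)$. It equals $k_0=\sqrt{(1-r)/r}$ between $J-\ell$ and $J$, and decreases from $k_0$ to $1/k_0$ along $J$. If $r=\frac12$, then $k\equiv1$.

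Let $\psi:\Sigma\to\overline{\mathbb D}$ be a Riemann map, and write $\psi=e^{2i\alpha_0}$ on the boundary. For $\sigma\in[0,1]$ put
$$\alpha_\sigma=(1-\sigma)\alpha_0+\sigma\alpha_1,\qquad a=a_\sigma=k^\sigma e^{i\alpha_\sigma}.$$
Then $\alpha_\sigma$ is nondecreasing, and $a(t+\ell)=-1/\overline{a(t)}$.

Let $\mathcal M_\sigma$ be the set of holomorphic maps $u=(m,w):\Sigma\to\mathbb C^2$, smooth up to the boundary, such that
$$z(t)=m(t)+a(t)w(t)$$
lies on $\gamma$ for all $t$ and defines a map $\mathbb R/2\ell\mathbb Z\to\gamma$ of degree one. Write $\hat z(t)=z(t+\ell)$, and $z(t)=\gamma(\tau(t))$ with $\tau(t+2\ell)=\tau(t)+1$. By the maximum principle, all these maps $u$ are bounded uniformly in $\sigma$ and $S$.

Define the weight $\rho=1/(1+|a|^2)$. It satisfies $\rho(t+\ell)=1-\rho(t)$. Its minimum is $r_\sigma=1/(1+k_0^{2\sigma})$, and $r_1=r$. With $v=e^{i\alpha_\sigma}w$, we have
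$$m=\rho z+(1-\rho)\hat z,\qquad v=\rho|a|(z-\hat z),\qquad |m|^2+|w|^2=\rho|z|^2+(1-\rho)|\hat z|^2.\tag{6}$$
Write $\lambda(z)=\frac12\operatorname{Im}(\bar z\,dz)$. Expanding $z=m+|a|v$ and $\hat z=m-v/|a|$ gives
$$\rho\,\lambda(z)+(1-\rho)\,\lambda(\hat z)=\lambda(m)+\lambda(w)+\tfrac12|w|^2d\alpha_\sigma+\rho\operatorname{Im}(\bar mv)\,d|a|.\tag{7}$$

**Lemma 7.** *For every $u\in\mathcal M_\sigma$ and every $t$, we have $0<\tau(t+\ell)-\tau(t)<1$.*

*Proof.* The function
$$\Gamma(x,y)=\frac{\gamma(y)-\gamma(x)}{\sin\pi(y-x)}$$
extends smoothly and without zeros to $\mathbb R^2$, with $\Gamma(x,x)=\gamma'(x)/\pi$. Choose a continuous argument for it.

Since $\Gamma(y,x+1)=-\Gamma(x,y)$, the difference $\arg\Gamma(y,x+1)-\arg\Gamma(x,y)$ is constant. Applying this twice shows that twice the constant is the total turning $2\pi$ of $\gamma$. So the constant is $\pi$. It follows that
$$\phi(t)=\arg\Gamma\big(\tau(t),\tau(t+\ell)\big)-\alpha_\sigma(t)$$
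is $\ell$-periodic. By (6), $w\in e^{i\phi}\mathbb R$ on $\partial\Sigma$.

Let $H$ be holomorphic on $\Sigma$ with $\operatorname{Im}H=\phi$ on the boundary. Then $we^{-H}$ is real on the boundary, hence constant. The constant is nonzero, since otherwise $z$ would be $\ell$-periodic and would have even degree. Thus $w$ has no zeros, and $z\ne\hat z$ everywhere.

So $\tau(t+\ell)-\tau(t)$ is never an integer. Its values at $t$ and at $t+\ell$ add up to $1$, so it lies in $(0,1)$. ∎

### 5.2 Maps with small energy on a box

Let $\vartheta(t)$ be a continuous argument of $z(t)-q$, and put
$$D(t)=\vartheta(t+\ell)-\vartheta(t)-\pi .$$
Fix a smooth odd function $\chi:\mathbb R\to[-1,1]$ equal to $1$ on $[1,\infty)$. Define
$$F_\bullet(u)=\int_{I_\bullet}\chi(D(t))\,dt,\qquad E_\bullet(u)=\int_{Q_\bullet}\big(|u'|^2+|w|^2\big).$$

**Lemma 8.** *There is a continuous function $\epsilon:[0,1]\to(0,\infty)$, with $\epsilon(1)$ depending only on $r$, such that the following hold for $u\in\mathcal M_\sigma$.*

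*(a) If $E_\bullet(u)\le2\epsilon(\sigma)$, then $F_\bullet(u)\neq0$.*

*(b) If $r<\frac12$, $E_R(u)\le2\epsilon(\sigma)$ and $z(t_0)=0$, then $z$ and $\hat z$ map $J$ into $(-\frac14,\frac14)$.*

*Proof.* We drop the subscript $\bullet$. The constants $K$ below depend only on a bound for the $C^1$ norm of $a_\sigma$ on $I\cup(I+\ell)$, and can be taken continuous in that bound. This norm is continuous in $\sigma$, and at $\sigma=1$ it depends only on $r$. So it is enough to prove (a) and (b) when $E$ is small in terms of $K$.

Extend $z$ and $\hat z$ to $Q$ by
$$Z=m+a(x)w,\qquad \hat Z=m+a(x+\ell)w .$$
The $L^2(Q)$ norms of $\nabla Z$, $\nabla\hat Z$ and $Z-\hat Z$ are at most $K\sqrt E$.

(a) Fix a smooth 1-form $\nu$ on $\mathbb C$ equal to $d\arg(\,\cdot-q)$ outside $B(q,1)$. We may take $\nu$ and $d\nu$ bounded by an absolute constant. Stokes' theorem for $Z^*\nu$ on $[x,x']\times[0,y]$ gives
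$$|\vartheta(x)-\vartheta(x')|\le K\Big(\int_0^1|\nabla Z(x,\cdot)|+\int_0^1|\nabla Z(x',\cdot)|+\int_I|\nabla Z(\cdot,y)|+\int_Q|\nabla Z|^2\Big).$$
Average over $x,x',y$, and do the same for $\hat Z$. If $\bar D$ is the mean of $D$ on $I$, we get
$$\int_I|D-\bar D|\le K(\sqrt E+E).$$
The trace inequality gives $\int_I|z-\hat z|^2\le KE$.

So for small $E$ there is a subset of $I$ of measure at least $\frac34$ on which $|D-\bar D|<\frac12$ and $|z-\hat z|<1$. On this subset $z$ and $\hat z$ subtend an angle less than $\pi/2$ at $q$, so $|D|>\pi/2$. Hence $\chi(D)$ is identically $1$ or identically $-1$ there, and $|F|\ge\frac12$.

(b) We have $\bar\partial Z=\frac12a'(x)w$. By the Sobolev inequality, its $L^4(Q)$ norm is at most $K\sqrt E$. Extend it to the reflected box by conjugate symmetry and by zero elsewhere, and subtract its Cauchy transform from $Z$. We obtain a function $f$, continuous on $Q$ and holomorphic inside, such that $f-Z$ is real on $I$ and
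$$\sup_Q|f-Z|+\|f'\|_{L^2(Q)}\le K\sqrt E .$$
Construct $\hat f$ from $\hat Z$ in the same way.

By Fubini's theorem, there is a half-disc $G\subset Q$, centred at $t_0$ and of radius at least $\frac38$, such that the integral of $|f'|^2+|\hat f'|^2+|f-\hat f|^2$ over its semicircle is at most $KE$. For small $E$ we therefore have:

* $|f-Z|$ and $|\hat f-\hat Z|$ are less than $\frac1{100}$;
* on the semicircle, $f$ and $\hat f$ stay within $\frac1{100}$ of a single point $\zeta_0$;
* on the diameter, each value of $f$ or $\hat f$ is either real or of modulus at least $\frac{99}{100}$.

We claim that $f(G)$ and $\hat f(G)$ miss the open set
$$W=\{\zeta:|\zeta|<\tfrac12,\ |\zeta-\zeta_0|>\tfrac1{10}\}.$$
Suppose that $f(G)$ meets $W$. Then $f$ is nonconstant, so it takes a nonreal value $\zeta\in W$ at an interior point. The part of $B(\zeta,\frac1{20})$ strictly on the same side of the real axis as $\zeta$ is connected and misses $f(\partial G)$. It is therefore contained in $f(G)$. Its area is at least $\pi/800$, which is impossible for small $E$. The same argument applies to $\hat f$.

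Since $|f(t_0)|<\frac1{100}$, the claim gives $|\zeta_0|\le0.11$. By connectedness, $f(G)$ and $\hat f(G)$ lie within $\frac1{10}$ of $\zeta_0$. Hence $|z|,|\hat z|<\frac14$ on $J$. The points of $\gamma$ in that disc are real. ∎

### 5.3 A constrained solution

Define
$$\mathcal Z_\sigma=\{u\in\mathcal M_\sigma:\ z(t_0)=0,\quad F_L(u)=0,\quad E_R(u)=\epsilon(\sigma),\quad F_R(u)<0\}.$$
By Lemma 8(a),
$$E_L(u)\ge\epsilon(\sigma)\quad\text{and}\quad E_R(u)\ge\epsilon(\sigma)\qquad\text{for }u\in\mathcal Z_\sigma.\tag{8}$$

**Lemma 9.** *Every $u\in\mathcal Z_\sigma$ satisfies*
$$\int_\Sigma|u'|^2+\frac12\int_{\partial\Sigma}|w|^2\,d\alpha_\sigma=r_\sigma A.\tag{9}$$

*Proof.* Integrate (7) over one period. By Stokes' theorem, the first two terms on the right give $\int_\Sigma|u'|^2$. The left side gives $\int_{t_0-\ell}^{t_0+\ell}\rho\,\lambda(z)$. If $r=\frac12$, this equals $A/2$ and $d|a|=0$, which proves (9).

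Let $r<\frac12$. By Lemma 8(b) and (6), the functions $z,\hat z,m,v$ are real on $J+\ell\mathbb Z$. So the last term of (7) vanishes identically. Also $\lambda(z)=0$ wherever $\rho$ varies. The left side therefore integrates to
$$r_\sigma\int_{t_0-\ell}^{t_0}\lambda(z)+(1-r_\sigma)\int_{t_0}^{t_0+\ell}\lambda(z).$$

By Lemma 7, for $t\in J$ the arc $\gamma([\tau(t),\tau(t+\ell)])$ is either the straight segment from $z(t)$ to $\hat z(t)$ or the complementary arc. In the first case $|D(t)+\pi|\le\frac12$, and in the second $|D(t)-\pi|\le\frac12$. By continuity, the same case holds throughout $J$. Since $|J|=\frac34$ and $F_R<0$, it is the first case. Thus the second integral is $0$ and the first is $A$. ∎

We now use the standard theory of holomorphic discs with totally real boundary conditions [MS, Chapters 3–4 and Appendices B–C]. The facts we need are these.

* On $W^{1,4}$ maps to $\mathbb C^2$, the operator $\bar\partial$ is Fredholm, of index $2$ plus the Maslov index. Its zeros are smooth.
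* A bounded sequence of solutions with bounded gradients has a smoothly convergent subsequence. If the energy is bounded and the gradients are not, rescaling produces a nonconstant holomorphic plane or disc.
* A Fredholm section of index $0$ with compact zero set has a mod 2 count of zeros. This count is invariant under homotopies whose total zero set is compact.

The dependence of our boundary condition on $t$ causes no difficulty. Near any boundary point, the substitution $(m,w)\mapsto(Z,\hat Z)$ turns the problem into a Cauchy–Riemann equation with a smooth zeroth-order term and the fixed boundary condition $\gamma\times\gamma$.

**Lemma 10.** *The set $\mathcal Z_1$ is nonempty.*

*Proof.* **Compactness.** Let $u_n\in\mathcal Z_{\sigma_n}$ with $\sigma_n\to\sigma$, and suppose that the gradients blow up at a point $\zeta_*$. The maps are bounded, so the bubble is not a plane. It is a nonconstant disc satisfying the boundary condition for a frozen value of $a$.

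Its components $m+aw$ and $m-w/\bar a$ are holomorphic discs with boundary on $\gamma$. Their degrees $n,n'$ are nonnegative and not both zero. By (6), the energy of the bubble is
$$\big(\rho n+(1-\rho)n'\big)A\ge r_\sigma A .$$
By (9), the bubble takes all the energy. Thus $\int|w_n|^2d\alpha_{\sigma_n}\to0$, and $\int|u_n'|^2\to0$ outside any small disc about $\zeta_*$.

Since $\alpha_{\sigma_n}'\ge\min(\alpha_0',\alpha_1')$, the Poincaré inequality gives $w_n\to0$ in $L^2$ outside that disc. One of $Q_L,Q_R$ lies outside it, which contradicts (8).

So a subsequence converges smoothly. The limit satisfies the three equations defining $\mathcal Z_\sigma$, and $F_R\le0$. Lemma 8(a) then gives $F_R<0$. Hence $\bigcup_\sigma\{\sigma\}\times\mathcal Z_\sigma$ is compact.

**Index.** The determinant of the tangent plane to the boundary condition has argument
$$\arg\gamma'(\tau(t))+\arg\gamma'(\tau(t+\ell))-\alpha_\sigma(t)\pmod\pi .$$
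This increases by $2\pi-\pi=\pi$ over one period. So the Maslov index is $1$, and $\bar\partial$ has index $3$. With the three scalar equations, $\mathcal Z_\sigma$ is the zero set of a Fredholm section of index $0$ over the open set $\{F_R<0\}$. It remains to show that the count at $\sigma=0$ is odd.

**The solutions at $\sigma=0$.** Identify $\Sigma$ with $\overline{\mathbb D}$ by $\psi$, and put
$$\Phi(\xi)=m(\xi^2)+\xi\,w(\xi^2).$$
Then $z(t)=\Phi(e^{i\alpha_0(t)})$. This identifies $\mathcal M_0$ with the holomorphic discs of degree one with boundary on $\gamma$. These are the Riemann maps onto the interior of $\gamma$.

An element $\dot\Phi$ of the kernel of the linearization corresponds to a holomorphic vector field $\dot\Phi/\Phi'$ on $\overline{\mathbb D}$ tangent to the boundary. The kernel therefore has dimension $3$, and $\mathcal M_0$ is cut out transversely.

The equation $z(t_0)=0$ is transverse on $\mathcal M_0$. Its solutions are parametrized by $b=\Phi^{-1}(q)\in\mathbb D$. On this disc define
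$$Y(b)=\begin{cases}\min\{E_R,\,2\epsilon(0)\}-\epsilon(0)&\text{if }F_R<0,\\ \epsilon(0)&\text{if }F_R\ge0.\end{cases}$$
By Lemma 8(a), $Y$ is continuous. The zero set of $(F_L,Y):\mathbb D\to\mathbb R^2$ is $\mathcal Z_0$, and near that set $Y=E_R-\epsilon(0)$. So the required count is the degree of $(F_L,Y)$ modulo 2.

**The degree.** Let $b\to b_*=e^{i\alpha_0(t_*)}$. The map $\Phi$ is a fixed Riemann map precomposed with a rotation of $\xi\mapsto(\xi-b)/(1-\bar b\xi)$. So all its derivatives tend to $0$ on compact subsets of $\overline{\mathbb D}\setminus\{b_*\}$, and the winding of $z$ concentrates at $t_*$ modulo $2\ell$. By dominated convergence,
$$F_\bullet\ \longrightarrow\ \int_{I_\bullet}\operatorname{sign}\sin\frac{\pi(t_*-t)}{\ell}\,dt .$$

The limit of $F_L$ vanishes at exactly two points of the circle, $t_*=-\frac12$ and $t_*=\ell-\frac12$, and it changes sign at each.

* At the first point, $F_R\to-1$ and $E_R\to0$. So $Y<0$ nearby.
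* At the second point, $F_R\to1$. So $Y>0$ nearby.

Hence $(F_L,Y)$ has winding number $\pm1$ on circles close to $\partial\mathbb D$. The count is odd. ∎

### 5.4 Stretching the neck

For each $S$, choose $u\in\mathcal Z_1$. By (9), there is $x_0\in[0,S]$ with
$$\int_0^1|u'(x_0+iy)|^2\,dy\le rA/S .$$
So the image under $u$ of the vertical segment at $x_0$ has length $O(S^{-1/2})$.

Cutting along this segment splits the left side of (9) into two parts, with
$$\mathcal E_L+\mathcal E_R=rA .$$
The regions $\Sigma\cap\{x\le0\}$ and $\Sigma\cap\{x\ge S\}$ have fixed shapes. They carry fixed nonzero boundary measures $d\alpha_1$, of masses $\theta$ and $\pi-\theta$. The Poincaré inequality on these regions gives $E_\bullet(u)\le K(\theta)\,\mathcal E_\bullet$. Put $\kappa=\epsilon(1)/K(\theta)$, which depends only on $r$ and $\theta$. Then (8) gives
$$\kappa\le\mathcal E_L\le rA-\kappa .$$

Let $[t_-,x_0]$ be the parameter interval that runs from the top of the segment, around the left cap, to its bottom. Put
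$$\tau_1=\tau(t_-),\qquad\tau_2=\tau(x_0),\qquad\tau_3=\tau(t_-+\ell),\qquad\tau_4=\tau(x_0+\ell).$$
Lemma 7 gives (2). On $[t_-,x_0]$ we have $|a|=k_0$ and $\rho=r$. Integrating (7) over this interval and applying Stokes' theorem gives
$$\mathcal A=\mathcal E_L+O(S^{-1/2}).$$

Finally, $\alpha_1(t_-)=-\theta$ and $\alpha_1(x_0)=0$. With $(m,w)=u(x_0)$, we therefore have, up to $O(S^{-1/2})$,
$$z_1=m+k_0e^{-i\theta}w,\qquad z_2=m+k_0w,\qquad z_3=m-k_0^{-1}e^{-i\theta}w,\qquad z_4=m-k_0^{-1}w .$$
These four points satisfy (1), because $rk_0=(1-r)/k_0$.

Let $S\to\infty$. By the observation at the start of §5, the quadruples $(\tau_j)$ have a convergent subsequence modulo integer translation. Its limit satisfies (1), (2) and (3). This proves Proposition 3, and with it Theorems A and B. ∎

## References

[AI1] T. Asano, Y. Ike, *The rectifiable rectangular peg problem*, arXiv:2412.21057.

[AI2] T. Asano, Y. Ike, *Liouville regular Jordan curves*, arXiv:2609.11598.

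[Ba] A. Barber, *Inscriptions of isosceles trapezoids in Jordan curves*, arXiv:2604.27717.

[BG] H. Boedihardjo, X. Geng, *Simple piecewise geodesic interpolation of simple and Jordan curves with applications*, Constr. Approx. 42 (2015), 161–180.

[FV] P. Friz, N. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge University Press, 2010.

[GL1] J. Greene, A. Lobb, *The rectangular peg problem*, Ann. of Math. 194 (2021), 509–517.

[GL2] J. Greene, A. Lobb, *Cyclic quadrilaterals and smooth Jordan curves*, Invent. Math. 234 (2023).

[GL3] J. Greene, A. Lobb, *Floer homology and square pegs*, arXiv:2404.05179.

[GL4] J. Greene, A. Lobb, *Jordan curves inscribe a positive measure of rectangles*, arXiv:2604.17116.

[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985), 307–347.

[LP] X. Li, Y. Pan, *Rectangular pegs on Jordan curves of finite $p$-variation*, arXiv:2609.04918.

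[Ma] B. Matschke, *Quadrilaterals inscribed in convex curves*, Trans. Amer. Math. Soc. 374 (2021); arXiv:1801.01945.

[MS] D. McDuff, D. Salamon, *$J$-holomorphic Curves and Symplectic Topology*, 2nd ed., American Mathematical Society, 2012.

[Oh] Y.-G. Oh, *Gromov–Floer theory and disjunction energy of compact Lagrangian embeddings*, Math. Res. Lett. 4 (1997), 895–905.

[Pa] I. Pak, *The discrete square peg problem*, arXiv:0804.0657.

[Sc] R. Schwartz, *A trichotomy for rectangles inscribed in Jordan loops*, arXiv:1804.00740.

[St] W. Stromquist, *Inscribed squares and square-like quadrilaterals in closed curves*, Mathematika 36 (1989), 187–197.

[Ta] T. Tao, *An integration approach to the Toeplitz square peg problem*, Forum Math. Sigma 5 (2017); arXiv:1611.07441.

[VZ] S. Vrećica, R. Živaljević, *Fulton–MacPherson compactification, cyclohedra, and the polygonal pegs problem*, arXiv:0810.1439.
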